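\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\def\G{\Gamma}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\F{\mathbb F}
\def\V{\mathcal V}
\def\X{\mathcal X}
\def\M{\mathcal M}
\def\D{\mathcal D}
\def\Hom{{\rm Hom}}
\def\cd{{\rm cd}}
\def\PSL{{\rm PSL}}
\def\<{\langle}
\def\>{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{Determining surface groups by their metanilpotent quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the fundamental group $\G$ of a closed orientable hyperbolic surface is determined by its finite metanilpotent quotients: if an arbitrary finitely-generated group $G$ has the same ones, then the largest residually nilpotent quotient of $G$ is isomorphic to $\G$. The Fitting length, two, is the least possible. It is enough to use extensions of $q$-groups of class at most two by nilpotent groups, for one prime $q$. We deduce that a cocompact Fuchsian group with a torsion-free normal subgroup of finite index and quotient $Q$ is determined by finite groups built from $Q$ and two nilpotent layers, and we identify the extension-closed classes of finite groups that determine it. For surfaces with cusps, metanilpotent groups determine the fundamental group together with its peripheral structure.
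\end{abstract}

\section{Introduction}

By a {\em variety} we shall mean a class $\V$ of finite groups that is closed under subgroups, quotients and finite direct products. For a finitely-generated group $G$, let $\V(G)$ be the set of isomorphism classes of quotients of $G$ that lie in $\V$. A finitely-generated, residually-$\V$ group $\G$ will be called {\em $\V$-rigid} if it is isomorphic to every finitely-generated, residually-$\V$ group $G$ with $\V(G)=\V(\G)$.

Bridson, Conder and Reid \cite{BCR} proved that the set of all finite quotients distinguishes a finitely-generated Fuchsian group from every other lattice in a connected Lie group. One would like to admit arbitrary groups as competitors, and to know how much of this set is needed. For a surface group the nilpotent quotients are not enough. Our main result is that the next class in the Fitting hierarchy, the class $\M$ of finite {\em metanilpotent} (nilpotent-by-nilpotent) groups, is enough.

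Throughout, a {\em surface group} is the fundamental group of a closed orientable surface of genus at least $2$. We write $\gamma_nG$ for the terms of the lower central series of $G$, and $\gamma_\omega G$ for their intersection.

\begin{theorem}\label{main}
Let $\G$ be a surface group and let $G$ be any finitely-generated group. If $\M(G)=\M(\G)$, then $G/\gamma_\omega G\cong\G$. Consequently $\G$ is $\V$-rigid for every variety $\V$ that contains $\M$.

Both statements remain true if $\M$ is replaced, for any one prime $q$, by the variety $\M_q$ of finite groups that have a normal $q$-subgroup of class at most $2$ with nilpotent quotient.
\end{theorem}

The group $G$ is not assumed to be finitely presented or linear, and no homomorphism between $G$ and $\G$ is given. In the theorem, the lower of the two nilpotent layers has bounded class and involves a single prime. Neither economy is possible in the upper layer.

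\begin{theorem}\label{sharp}
Let $\G$ be a surface group that is residually-$\V$. Then $\G$ is not $\V$-rigid in either of the following cases:
\begin{enumerate}
\item[{\rm (a)}] there is $d\ge0$ such that the $d$-th derived subgroup of every group in $\V$ is nilpotent;
\item[{\rm (b)}] some prime divides the order of no group in $\V$.
\end{enumerate}
\end{theorem}

In particular, {\em the finite soluble groups of Fitting length at most $h$ determine a surface group if and only if $h\ge2$.}

A Fuchsian group with torsion may be perfect, so that it has no non-trivial soluble quotients. A single further quotient, chosen to detect the torsion, compensates for this. We write $\M\X$ for the variety of finite groups that are metanilpotent-by-$\X$.

\begin{theorem}\label{torsion}
Let $\G$ be a cocompact Fuchsian group that has a torsion-free normal subgroup with quotient in a variety $\X$, and let $\V$ be a variety containing $\M\X$. Then every finitely-generated group $G$ with $\V(G)=\V(\G)$ maps onto $\G$, and $\G$ is $\V$-rigid.
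\end{theorem}

\begin{corollary}\label{classify}
Let $\V$ be a variety that is closed under extensions, and let $\G$ be a cocompact Fuchsian group that is residually-$\V$. Then $\G$ is $\V$-rigid if and only if $\V$ contains all groups of prime order.
\end{corollary}

For surfaces with cusps we obtain the same Fitting length once the peripheral elements are marked. Given $w_1,\dots,w_n\in G$ and conjugacy classes $C_1,\dots,C_n$ of a finite group $Q$, let $h(G,\underline w;Q,\underline C)$ be the number of homomorphisms $G\to Q$ that send each $w_i$ into $C_i$.

\begin{theorem}\label{cusps}
Let $\G$ be a torsion-free non-uniform lattice in $\PSL(2,\R)$, and let $c_1,\dots,c_n\in\G$ be represented by positively oriented simple loops around the $n$ cusps. Let $G$ be a finitely-generated group with elements $w_1,\dots,w_n$ such that
$$h(G,\underline w;Q,\underline C)=h(\G,\underline c;Q,\underline C)$$
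for all $Q\in\M$ and all $\underline C$. Then there is an isomorphism $G/\gamma_\omega G\to\G$ that takes each $w_i$ to a conjugate of $c_i$.
\end{theorem}

For example, a word in the free group of rank $2g$ that has the same distribution as $[a_1,b_1]\cdots[a_g,b_g]$ on every finite metanilpotent group is the image of this word under an automorphism. We have not been able to remove the marking from Theorem \ref{cusps}, so we do not decide whether free groups are $\M$-rigid; see Question \ref{free}.

\medskip

Most earlier work uses all finite quotients. Wilton \cite{Wil} distinguished surface groups among limit groups and deduced that the set of surface words is closed in the profinite topology. Morales \cite{Mor} enlarged the class of competitors to groups with certain abelian hierarchies. Bridson, McReynolds, Reid and Spitler \cite{BMRS} proved that some arithmetic triangle groups are profinitely rigid in the absolute sense. It is reported in \cite{KV} that Goel has announced the absolute profinite rigidity of free groups and surface groups; we have not seen that work and do not use it. For surface groups, absolute profinite rigidity is the case of Theorem \ref{main} in which $\V$ consists of all finite groups. Concerning smaller varieties, Boggi and Zalesskii \cite{BZ} compared Fuchsian groups with one another by their pro-$\V$ completions, and Jaikin-Zapirain \cite{JZ} proved that a group in the soluble genus of a free or surface group is residually-$p$ for every prime $p$.

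Our proof goes through Poincar\'e duality. The hypothesis of Theorem \ref{main} supplies a homology class $\omega$ of $H=G/\gamma_\omega G$ such that cap product with $\omega$ is an isomorphism for all finite coefficient modules of characteristic $q$ on which $H$ acts as a nilpotent group. We need the same conclusion for the module $\F_qH$. It is provided by a local-global principle: a linear system over the group ring that is uniquely solvable over every lower central quotient is solvable. One finds a solution among formal series with well-ordered support, and a second solution using the opposite order. The quotients force the two to coincide, and so the support is finite.

The paper is arranged as follows. Section 2 collects facts about completions. The local-global principle is proved in Section 3. In Section 4 we show that $H$ has a finite projective resolution of length two; this is the counterpart for surface groups of a theorem of Ionin, Ivanov, Kuzminskiy and Mikhailov \cite{IIKM} on parafree groups. Section 5 contains the proof of Theorem \ref{main}. Torsion and cusps are treated in Section 6, and the counterexamples are constructed in Section 7.

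\section{Completions}

We write $G_\V$ for the pro-$\V$ completion of $G$; see \cite{RZ} for background. The following is due to Dixon, Formanek, Poland and Ribes \cite{DFPR}; see also \cite[\S3.2]{RZ}.

\begin{theorem}\label{dfpr}
For finitely-generated groups $G$ and $\G$ the following are equivalent: $\V(G)=\V(\G)$; $\ G_\V\cong\G_\V$; $\ |\Hom(G,Q)|=|\Hom(\G,Q)|$ for all $Q\in\V$.
\end{theorem}

(The last condition implies the first because it determines the number of epimorphisms onto $Q$, by induction on $|Q|$.) The next lemma is the pro-$\V$ form of \cite[Lemma 4.1]{BCR}.

\begin{lemma}\label{hopf}
If $G$ is finitely generated and residually-$\V$, and $\V(G)=\V(\G)$, then every epimorphism $G\to\G$ is an isomorphism.
\end{lemma}

\begin{proof}
For $Q\in\V$, the injection $\Hom(\G,Q)\to\Hom(G,Q)$ is a bijection by Theorem \ref{dfpr}. So the kernel of $G\to\G$ dies in every quotient that lies in $\V$.
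\end{proof}

\begin{lemma}\label{para}
Suppose that a finitely-generated group $G$ has the same finite nilpotent quotients as a surface group $\G$, and let $H=G/\gamma_\omega G$. Then each $H/\gamma_nH$ is torsion-free. For every prime $p$, the group $H$ is residually-$p$ and has the same pro-$p$ completion as $\G$.
\end{lemma}

\begin{proof}
The nilpotent groups $H/\gamma_nH$ and $\G/\gamma_n\G$ have isomorphic profinite completions. The lower central factors of $\G$ are free abelian \cite{Lab}, so this completion is torsion-free, and hence so is $H/\gamma_nH$. Finitely-generated torsion-free nilpotent groups are residually-$p$, and every map from $G$ to a finite $p$-group factors through $H$.
\end{proof}

We shall use two standard properties of the pro-$p$ completion of a surface group of genus $g$. An open subgroup of index $m$ is the completion of a surface group, with abelianisation $\Z_p^{\,2+(2g-2)m}$. A closed subgroup of infinite index is a free pro-$p$ group; see \cite[Chapter I, \S4.5]{Se}.

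\section{A Local-Global Principle for Group Rings}

In this section $k$ is a field, and $H$ is a finitely-generated, residually nilpotent group for which every $\Lambda_n=H/\gamma_nH$ is torsion-free.

Order each of the free abelian groups $\gamma_nH/\gamma_{n+1}H$. The lexicographic order on $H$ is bi-invariant, and it induces bi-invariant orders on the $\Lambda_n$. We write $k((H))$ and $k((\Lambda_n))$ for the Malcev--Neumann division rings of formal sums with well-ordered support \cite{Neu}.

Let $S_n\subset k((H))$ consist of the series whose support meets each coset of $\gamma_nH$ in a finite set. Then $kH\subset S_n\subset S_{n+1}$, and summing over cosets defines a map
$$\pi_n:S_n\to k((\Lambda_n)).$$
If $X,Y\subset\Lambda_n$ are well-ordered, then an element of $\Lambda_n$ has only finitely many expressions $xy$ with $x\in X$ and $y\in Y$. Hence $S_n$ is a subring and $\pi_n$ is a ring homomorphism. This way of specialising series, and the following lemma, go back to Eizenbud and Lichtman \cite{EL}.

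\begin{lemma}\label{division}
$S=\bigcup_nS_n$ is a division ring. If $0\neq x\in S$, then $\pi_n(x)\ne0$ for all large $n$.
\end{lemma}

\begin{proof}
Let $ah$, with $a\in k$ and $h\in H$, be the least term of $x$. For large $n$ no other element of the support lies in $h\gamma_nH$. Thus $\pi_n(x)\neq0$, and $x=ah(1-y)$, where $y\in S_n$ and the support of $y$ maps onto a well-ordered set $Y$ of elements greater than $1$ in $\Lambda_n$. By Neumann's lemma \cite{Neu}, each element of $\Lambda_n$ is a product of a sequence of elements of $Y$ in only finitely many ways. So $(1-y)^{-1}=\sum_j y^j$ lies in $S_n$.
\end{proof}

\begin{proposition}\label{localglobal}
Let $A$ be an $r\times s$ matrix over $kH$ and let $c\in(kH)^s$. If, for every $n$, the system $xA=c$ has exactly one solution in $(k\Lambda_n)^r$, then it has a solution in $(kH)^r$.
\end{proposition}

\begin{proof}
Let $x_n$ be the solution over $k\Lambda_n$. By uniqueness, the rows of $\pi_n(A)$ are independent over $k\Lambda_n$. This ring is an Ore domain, so $\pi_n(A)$ has a right inverse over its division ring of fractions, and hence over $k((\Lambda_n))$. By Lemma \ref{division}, a linear relation between the rows of $A$ over $S$ would give one over $k((\Lambda_n))$ for large $n$. Therefore $A$ has a right inverse $B$ over $S$. Put $x=cB\in S^r$. For large $n$,
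$$\pi_n(x)=\pi_n(c)\pi_n(B)=x_n\pi_n(AB)=x_n .$$

Now reverse the order on $H$ and repeat the argument. We obtain a vector $x'$ of series whose supports are well-ordered for the opposite order, and $\pi_n(x')=x_n$ for large $n$.

Regard the entries of $x-x'$ as functions on $H$, and fix $m$ so that they have finite support on each coset of $\gamma_mH$. On a given coset this finite support injects into $\Lambda_n$ for large $n$, while $\pi_n(x)=\pi_n(x')$. Thus $x=x'$. A set that is well-ordered both for an order and for its opposite is finite, so $x\in(kH)^r$. Finally, $xA-c$ vanishes over $k\Lambda_n$ for all large $n$, and is therefore zero.
\end{proof}

\begin{corollary}\label{iso}
Let $k$ be finite, and let $\phi:P\to P'$ be a homomorphism of finitely-generated projective left $kH$-modules. Suppose that $M\otimes_{kH}\phi$ is an isomorphism for every finite simple right module $M$ on which $H$ acts as a nilpotent group. Then $\phi$ is an isomorphism.
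\end{corollary}

\begin{proof}
Simple $k\Lambda_n$-modules are finite \cite{Hall}. A non-zero finitely-generated left $k\Lambda_n$-module $L$ therefore has a finite simple quotient $V$, and then $V^*\otimes_{k\Lambda_n}L\neq0$. Applying this to the cokernel of $\phi_n=k\Lambda_n\otimes_{kH}\phi$, we see that $\phi_n$ is onto. It then splits, and the same observation shows that its kernel is zero.

Write $P=(kH)^re$ with $e$ an idempotent matrix. An element of $\ker\phi$ vanishes in every $(k\Lambda_n)^r$, so $\phi$ is injective. Embed $P'$ as a summand in a free module of finite rank. For $c\in P'$, the conditions $x(1-e)=0$ and $\phi(xe)=c$ form a linear system that has exactly one solution over each $k\Lambda_n$. Proposition \ref{localglobal} shows that $c$ lies in the image of $\phi$.
\end{proof}

\section{Finiteness Properties and $L^2$-Betti Numbers}

To apply Corollary \ref{iso} we need a finite resolution. The next proposition provides one. Its analogue for subgroups of the pronilpotent completion of a free group is \cite[Theorem B]{IIKM}. As in that paper, a tree is obtained by comparing two opposite Novikov expansions.

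\begin{proposition}\label{fp}
Let $H$ be a finitely-generated, residually-$p$ group whose pro-$p$ completion is that of a surface group of genus $g$. Then $H$ is virtually free-by-cyclic. It is of type {\rm FP}, with $\cd(H)\le2$ and $\chi(H)=2-2g$.
\end{proposition}

Put $H_0=H$ and $H_{i+1}=[H_i,H_i]H_i^p$. The abelianisation of $H_i$ has no $p$-torsion, so $H_i\to H_i/H_{i+1}$ factors through a free abelian group. Since $\bigcap H_i=1$, the group $H$ is residually finite rationally solvable (RFRS).

We recall what we need from Kielak's work on such groups \cite{Kie}. The ring $\Q H$ embeds in its Linnell division ring $\D_H$, and dimensions of homology groups over $\D_H$ are $L^2$-Betti numbers. If $N<H$ has finite index, then $\D_H=\bigoplus_\tau\D_N\tau$, where $\tau$ runs over a right transversal. If $z:N\to\Z$ is an epimorphism with kernel $K$, and $z(t)=1$, then $\D_N$ is the Ore localisation of the twisted Laurent polynomial ring $\D_K[t^{\pm1}]$. Thus $\D_N$ embeds in each of the twisted Laurent series rings $\D_K((t))$ and $\D_K((t^{-1}))$. Their subrings $\Q K((t))$ and $\Q K((t^{-1}))$ are the two {\em Novikov rings} of $z$. The following is \cite[Theorem 5.2]{Kie} for a chain complex with two terms.

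\begin{theorem}[Kielak]\label{kielak}
Let $H$ be a non-trivial finitely-generated RFRS group, and let $U$ be a square matrix over $\Q H$ that is invertible over $\D_H$. There are a subgroup $N$ of finite index and an epimorphism $z:N\to\Z$ such that $U$, regarded as a map of free $\Q N$-modules, is invertible over both Novikov rings of $z$.
\end{theorem}

\begin{lemma}\label{kernel}
Under the hypotheses of Proposition {\rm\ref{fp}}, there are a subgroup $N<H$ of finite index and an epimorphism $z:N\to\Z$ whose kernel $K$ is the free product of a finitely-generated group and a free group.
\end{lemma}

\begin{proof}
Let $X$ be a finite generating set for $H$, and let $I$ be the augmentation ideal of $\Q H$. Partition $X=X_0\sqcup X_1$ so that the elements $s-1$ with $s\in X_0$ form a basis of $\D_H\otimes_{\Q H}I$. Taking coordinates defines a map of left $\Q H$-modules
$$\lambda:I\to\D_H^{X_0}.$$
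The module $L=I/\sum_{s\in X_0}\Q H(s-1)$ satisfies $\D_H\otimes L=0$. We can therefore choose $|X_1|$ relations between the generators $s-1$ of $I$, with matrix $(V\ U)$, such that the square block $U$ belonging to $X_1$ is invertible over $\D_H$. Take $N$ and $z$ from Theorem \ref{kielak}, and define the {\em height} of $n\tau\in H$, for $n\in N$, to be $z(n)$. The invertibility of $U$ over the Novikov rings has two consequences.

First, $L$ is finitely generated over $\Q K$. Indeed, $L$ is a quotient of the cokernel of $U$. On truncating the two inverses of $U$, we express each standard $\Q N$-generator of this cokernel as a combination of the standard generators with coefficients of $t$-degree in $[1,m]$, and also with coefficients of $t$-degree in $[-m,-1]$, for some $m$. So the translates of these generators by $1,t,\dots,t^{m}$ generate over $\Q K$.

Secondly, $\lambda$ sends $\sum_{s\in X_1}a_s(s-1)$ to $-(a_s)U^{-1}V$, so both Laurent expansions of the coordinates of $\lambda$ have coefficients in $\Q K$. We obtain $\Q N$-linear maps $\lambda^+$ and $\lambda^-$ from $I$ to $X_0$-tuples of formal rational combinations of elements of $H$. The height is bounded below on the support of each $\lambda^+(x)$, and bounded above on the support of each $\lambda^-(x)$.

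To the edge $(h,s)$ of the Cayley graph of $H$ associate its boundary $h(s-1)\in I$. By the first consequence, there is a subgraph $Y$, consisting of all vertices, all $X_0$-edges and finitely many $K$-orbits of $X_1$-edges, whose edges have boundaries spanning $I$. So $Y$ is connected.

Let $e=(h,s)$ be an $X_0$-edge. The coefficient of $h$ in the $s$-coordinate of $\lambda^\pm$ is a linear functional on $I$ that takes the value $1$ on $e$ and $0$ on every other $X_0$-edge. If the height of $h$ is sufficiently negative, then the functional given by $\lambda^+$ also vanishes on all $X_1$-edges of $Y$. If it is sufficiently positive, the one given by $\lambda^-$ does. In either case $e$ lies on no circuit in $Y$.

Thus all but finitely many $K$-orbits of edges of $Y$ consist of separating edges. Collapsing the remaining edges produces a tree on which $K$ acts with trivial edge stabilisers. Since only finitely many orbits of edges were collapsed, the vertex stabilisers are finitely generated, and only finitely many orbits of vertices have non-trivial stabilisers. Bass--Serre theory completes the proof.
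\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{fp}}]
We claim that the group $K$ of Lemma \ref{kernel} is free. If not, then by the theorems of Grushko and Kurosh it has a finite, non-zero number of conjugacy classes of maximal non-cyclic freely indecomposable subgroups, and these are finitely generated. As $N$ permutes these classes, some such subgroup $A$ is normalised by an element $n\in N\smallsetminus K$. The group $B=A\rtimes\<n\>$ has an infinite finitely-generated normal subgroup of infinite index, so $b_1^{(2)}(B)=0$ by \cite{Gab}.

On the other hand, Morales \cite[Theorem A]{Mor} proved that under our hypotheses every two-generator subgroup of $H$ is free. Hence $B$ is not abelian, and its closure $\overline B$ in the pro-$p$ completion of $H$ is a non-abelian free pro-$p$ group or the completion of a surface group. We now argue as in \cite[\S3]{BCR} and \cite{BR}. Intersect $B$ with the Frattini series of $\overline B$. This gives normal subgroups $B_i$ of finite index, with trivial intersection. Since $B_i$ is dense in the corresponding open subgroup of $\overline B$, we have $b_1(B_i)\ge|B:B_i|$. For a finitely-generated group, $b_1^{(2)}(B)\ge\limsup b_1(B_i)/|B:B_i|$ by \cite{LO}. This contradiction proves the claim.

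A finitely-generated free-by-cyclic group is finitely presented \cite{FH} and has cohomological dimension at most $2$, so $N$ is of type FP. As $H$ is torsion-free, it too is of type FP and of dimension at most $2$; see \cite[Chapter VIII]{Bro}. By Shapiro's lemma, $H_2(N;\D_K[t^{\pm1}])=H_2(K;\D_K)=0$. Ore localisation is exact, so $b_2^{(2)}(N)=0$, and hence $b_2^{(2)}(H)=0$. Finally, $b_1(H_i)=2+(2g-2)|H:H_i|$, so L\"uck's approximation theorem \cite{Lu} gives $b_1^{(2)}(H)=2g-2$. Therefore $\chi(H)=2-2g$.
\end{proof}

\section{The Proof of Theorem \ref{main}}

Since $\M_q\subset\M$, it is enough to treat $\M_q$. Let $\G$ have genus $g$, suppose that $\M_q(G)=\M_q(\G)$, and fix an isomorphism between the pro-$\M_q$ completions. Put $k=\F_q$ and $H=G/\gamma_\omega G$. The variety $\M_q$ contains all finite nilpotent groups, so Lemma \ref{para} and Proposition \ref{fp} apply to $H$.

\begin{lemma}\label{duality}
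There is a class $\omega\in H_2(H;k)$ such that
$$\cap\,\omega:H^i(H;M)\to H_{2-i}(H;M)$$
is an isomorphism for all $i$ and every finite simple $kH$-module $M$ on which $H$ acts as a nilpotent group.
\end{lemma}

\begin{proof}
Consider an epimorphism from $H$ to a finite nilpotent group $Q$ of order prime to $q$. Let $H_Q$, $G_Q$ and $\G_Q$ be the kernels of the resulting maps from $H$, $G$ and $\G$ to $Q$.

The kernel of a homomorphism from $G_Q$ to a finite $q$-group of class at most $2$ has a normal core in $G$ whose quotient lies in $\M_q$. The same is true for $\G_Q$. So $G_Q$ and $\G_Q$ have the same maximal pro-$q$ quotient of class at most $2$. This quotient determines $H^1(-;k)$. It also determines the kernel of the cup product $H^1\otimes H^1\to H^2$, because a sum of cup products vanishes exactly when the map to the maximal elementary abelian $q$-quotient lifts to the corresponding central extension by $\Z/q$. Since $\G_Q$ is a surface group, we conclude that
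\begin{equation}\label{dim}
\dim H^1(G_Q;k)=2+(2g-2)|Q|,
\end{equation}
that the cup products span a line $\ell_Q\subset H^2(G_Q;k)$, and that the cup product is a non-degenerate form with values in $\ell_Q$.

Choose a class in $H_2(G;k)$ that does not vanish on the line $\ell_1\subset H^2(G;k)$, and let $\omega$ be its image in $H_2(H;k)$. As $|Q|$ is invertible in $k$, the transfer of this class to $G_Q$ does not vanish on $\ell_Q$, and the transfer $\omega_Q\in H_2(H_Q;k)$ of $\omega$ is non-zero. By Proposition \ref{fp},
$$\dim H^1(H_Q;k)=1+\dim H_2(H_Q;k)+(2g-2)|Q|.$$
But $H^1(H_Q;k)$ injects into $H^1(G_Q;k)$. Comparison with (\ref{dim}) shows that this injection is onto and that $H_2(H_Q;k)$ is spanned by $\omega_Q$. Hence $\cap\,\omega_Q:H^i(H_Q;k)\to H_{2-i}(H_Q;k)$ is an isomorphism for all $i$.

By Shapiro's lemma, $\cap\,\omega$ is an isomorphism with coefficients in $kQ$, and hence in any summand of $kQ$. A finite nilpotent group that acts faithfully on a simple module of characteristic $q$ has order prime to $q$. So, by Maschke's theorem, every $M$ in the statement is such a summand.
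\end{proof}

We shall recognise $H$ by the following result from \cite{Bow}.

\begin{theorem}[Bowditch]\label{bowditch}
Let $k$ be a field and let $H$ be a group of type ${\rm FP}_2$ over $k$. If $H^2(H;kH)$ is one-dimensional, then $H$ has a subgroup of finite index that is the fundamental group of a closed aspherical surface.
\end{theorem}

\begin{proof}[{\bf Proof of Theorem \ref{main}}]
Take a resolution $0\to P_2\to P_1\to P_0\to k\to0$ by finitely-generated projective left $kH$-modules, with $P_0=kH$. Make $P^i=\Hom_{kH}(P_i,kH)$ a left module by means of the involution $h\mapsto h^{-1}$. Cap product with $\omega$ is induced by a chain map $P^{2-*}\to P_*$, whose mapping cone is
$$C:\qquad 0\longrightarrow P^0\stackrel{\alpha}{\longrightarrow}P^1\oplus P_2\longrightarrow P^2\oplus P_1\stackrel{\beta}{\longrightarrow}P_0\longrightarrow0 .$$
By Lemma \ref{duality}, $M\otimes_{kH}C$ is exact for every finite simple $M$ on which $H$ acts as a nilpotent group.

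The image of $\beta$ contains the augmentation ideal, and so does the image of the dual map $\alpha^*:P_1\oplus P^2\to P_0$. The cokernels of these two maps are therefore quotients of the trivial module $k$, and they vanish because $k\otimes_{kH}C$ is exact. Thus $\beta$ is a split surjection and $\alpha$ is a split injection. It follows that $C$ is the direct sum of a contractible complex and a single map of finitely-generated projective modules
$$\phi:{\rm coker}\,\alpha\to\ker\beta .$$
Corollary \ref{iso} applies to $\phi$, and so $C$ is exact. In particular
$$H^2(H;kH)\cong H_0(H;kH)=k .$$

By Theorem \ref{bowditch}, $H$ is virtually the fundamental group of a closed aspherical surface. Being torsion-free, it is itself such a group \cite{EM}. Its abelianisation is $\Z^{2g}$, so $H\cong\G$.

Finally, $\G$ is residually nilpotent, so it is residually-$\V$ for every variety $\V\supset\M_q$. If $G$ is residually-$\V$ and $\V(G)=\V(\G)$, then the epimorphism $G\to H\cong\G$ is an isomorphism by Lemma \ref{hopf}.
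\end{proof}

\section{Torsion and Cusps}

\subsection{Cocompact Fuchsian groups}

As in \cite[\S6]{BCR}, the last step is to recover the signature. We read it from the action of a finite quotient on homology.

\begin{proof}[{\bf Proof of Theorem \ref{torsion}}]
Let $\G_0$ be a torsion-free normal subgroup with $Q=\G/\G_0\in\X$. It is a surface group, so $\G$ is residually-$\V$. Fix an isomorphism $G_\V\cong\G_\V$, and let $G_0$ be the kernel of the resulting epimorphism $G\to Q$. A normal subgroup of $G_0$ with quotient in $\M$ has a normal core in $G$ with quotient in $\M\X$, and likewise for $\G_0$. We therefore obtain an isomorphism $(G_0)_\M\cong(\G_0)_\M$ that respects the outer actions of $Q$.

By Theorem \ref{main}, $\Delta_0=G_0/\gamma_\omega G_0$ is isomorphic to $\G_0$. It is a normal subgroup of $\Delta=G/\gamma_\omega G_0$, with quotient $Q$. By Lemma \ref{hopf}, it suffices to prove that $\Delta\cong\G$.

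The groups $H_1(-;\Z_3)$ and $H^2(-;\F_3)$ of a surface group can be computed from its pro-$3$ completion, so they are the same $Q$-modules for $\Delta_0$ as for $\G_0$. In the case of $\G_0$, the first is faithful and the second is trivial. Thus $Q$ embeds in ${\rm Out}(\Delta_0)$ as a group of orientation-preserving mapping classes. By Nielsen realisation \cite{Ker}, it acts by isometries on a closed hyperbolic surface $\Sigma'$ with fundamental group $\Delta_0$. Since $\Delta_0$ has trivial centre, $\Delta$ is the orbifold fundamental group of $\Sigma'/Q$, and so it is a cocompact Fuchsian group.

Let $\Sigma={\bf H}^2/\G_0$. By the Lefschetz formula, a non-trivial element of $Q$ fixes $2-{\rm tr}$ points of $\Sigma$ and of $\Sigma'$, where ${\rm tr}$ is its common trace on first homology. On each surface, the points with non-trivial stabiliser form a finite $Q$-set with cyclic stabilisers and no free orbits. Such a $Q$-set is determined by the numbers of fixed points of the non-trivial cyclic subgroups of $Q$. Hence $\Sigma/Q$ and $\Sigma'/Q$ have the same periods. They have the same genus by the Riemann--Hurwitz formula, and so $\Delta\cong\G$.
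\end{proof}

\subsection{Surfaces with cusps}

We reduce to the closed case by doubling, a device that Wilton \cite{Wil} used for surface words.

\begin{proof}[{\bf Proof of Theorem \ref{cusps}}]
Let $G'$ be a second copy of $G$, and put
$$DG=\<\,G,\,G',\,t_1,\dots,t_n\mid t_1=1,\ t_iw_it_i^{-1}=w_i'\ \ (1\le i\le n)\,\>.$$
Define $D\G$ in the same way; it is a surface group. For $Q$ finite, $|\Hom(DG,Q)|$ is determined by the numbers $h(G,\underline w;Q,\underline C)$: it equals
$$\frac1{|Q|}\sum_{\underline C}h(G,\underline w;Q,\underline C)^2\prod_i\frac{|Q|}{|C_i|}.$$
So $\M(DG)=\M(D\G)$, and Theorem \ref{main} gives $DG/\gamma_\omega DG\cong D\G$.

The group $H=G/\gamma_\omega G$ is a retract of this surface group. Summing the hypothesis over $\underline C$ shows that $b_1(H)=b_1(\G)<b_1(D\G)$. So $H$ has infinite index, and is free of the same rank as $\G$.

The image of $c_i$ in the first lower central factor of $\G$ in which it survives is not a proper multiple. Hence, for every prime $p$, there is a finite nilpotent quotient of $\G$ in which $c_i$ is not a $p$-th power. For $i\ne j$ there is also a finite nilpotent quotient that kills $c_j$ and not $c_i$; one can take it to be abelian if $n\ge3$, and a Heisenberg group if $n=2$. By hypothesis the $w_i$ have the same properties. They therefore generate pairwise non-conjugate maximal cyclic subgroups of $H$.

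It follows that $E=\<H,s_1,\dots,s_n\mid[s_i,w_i]=1\>$ is an iterated extension of centralisers of a free group, and so is residually free; see \cite{CG}. The kernel of the map $E\to\Z$ that kills $H$ and sends each $s_i$ to $1$ is a chain of copies of $H$, with consecutive copies joined along all the $\<w_i\>$. It contains the double $DH$. Thus $DH$ is residually nilpotent. As the kernel of $DG\to DH$ lies in $\gamma_\omega DG$, we obtain $DH\cong D\G$.

A minimal splitting of a surface group over infinite cyclic subgroups is dual to a family of disjoint simple closed curves \cite[Theorem III.2.6]{MS}. So $H$ is the fundamental group of a compact orientable surface with $n$ boundary components, represented up to orientation by the $w_i$. The rank of $H$ determines the genus of this surface. The sum of the $w_i$ vanishes in every finite abelian quotient, and hence in $H_1(H;\Z)$, so they are all positively oriented for one of its two orientations. The classification of surfaces now gives the required isomorphism.
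\end{proof}

\section{Quotients That Do Not Suffice}

Our counterexamples are obtained by adjoining to $\G$ a solution of an equation, in the manner of Baumslag's constructions of parafree groups \cite{Bau}.

\begin{lemma}\label{adjoin}
Let $\G$ be a cocompact Fuchsian group that is residually-$\V$, and let $r(t)\in\G*\<t\>$. Suppose that $r(t)=1$ has no solution in $\G$, but that for every $Q\in\V$ and every homomorphism $\G\to Q$ it has exactly one solution in $Q$. Then $\G$ is not $\V$-rigid.
\end{lemma}

\begin{proof}
By uniqueness, the solutions in the quotients of $\G$ that lie in $\V$ define a solution $t\in\G_\V$. Let $G=\<\G,t\><\G_\V$. Every homomorphism $\G\to Q$ with $Q\in\V$ extends to $\G_\V$, and hence to $G$. The extension to $G$ is unique, because the image of $t$ must solve the equation. So $\V(G)=\V(\G)$.

Now $\G$ is a proper subgroup of $G$. A cocompact Fuchsian group is not isomorphic to a proper subgroup of itself: subgroups of infinite index are virtually free, and Euler characteristic is multiplicative in the index. Hence $G\not\cong\G$.
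\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{sharp}}]
In case (b), let $\ell$ be the missing prime, and let $w$ generate a maximal infinite cyclic subgroup of $\G$. Lemma \ref{adjoin} applies to the equation $t^\ell=w$. This argument is valid for every cocompact Fuchsian group that is residually-$\V$.

In case (a), choose an epimorphism $\G\to A_5$. Every function $A_5\to A_5$ is given by a word with constants \cite{MR}, so evaluation maps $\G*\<t\>$ onto the group of all such functions under pointwise multiplication. This group is perfect. Hence some element $u(t)$ of the $(d+1)$-st derived subgroup of $\G*\<t\>$ induces a function on $A_5$ with no fixed point, and the equation $t=u(t)$ has no solution in $\G$.

Now take a homomorphism $\G\to Q$ with $Q\in\V$, and let $P$ be the $d$-th derived subgroup of $Q$. All values of $u$ on $Q$ lie in $P$. Moreover $u$ is a product of commutators of words whose values lie in $P$. So if $x\equiv y$ modulo $\gamma_jP$, then $u(x)\equiv u(y)$ modulo $\gamma_{j+1}P$. Since $P$ is nilpotent, some iterate of $u:Q\to Q$ is constant. Thus $u$ has exactly one fixed point, and Lemma \ref{adjoin} applies.
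\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{classify}}]
If $\V$ omits a group of prime order, we use case (b) above. Otherwise $\V$ contains all finite soluble groups, and so $\M\V\subset\V$. Since $\G$ is residually-$\V$ and has finitely many conjugacy classes of torsion elements, it has a torsion-free normal subgroup with quotient in $\V$. Theorem \ref{torsion} applies with $\X=\V$.
\end{proof}

Proposition \ref{localglobal} depends on the uniqueness of the solutions. For a surface this comes from duality, since an isomorphism has only one inverse. To recognise a free group without marked cusps one would have to split a presentation of the augmentation ideal, and such splittings are not unique. Our method therefore leaves the following question open.

\begin{question}\label{free}
If a finitely-generated, residually nilpotent group has the same finite metanilpotent quotients as a free group, must it be free?
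\end{question}

\begin{thebibliography}{99}

\bibitem{Bau} G. Baumslag, Some groups that are just about free, {\em Bull. Amer. Math. Soc.} 73 (1967), 621--622.

\bibitem{BZ} M. Boggi and P. Zalesskii, A restricted Magnus property for profinite surface groups, arXiv:1408.5419.

\bibitem{Bow} B.H. Bowditch, Planar groups and the Seifert conjecture, {\em J. Reine Angew. Math.} 576 (2004), 11--62.

\bibitem{BCR} M.R. Bridson, M.D.E. Conder and A.W. Reid, Determining Fuchsian groups by their finite quotients, {\em Israel J. Math.} 214 (2016), 1--41; arXiv:1401.3645.

\bibitem{BMRS} M.R. Bridson, D.B. McReynolds, A.W. Reid and R. Spitler, On the profinite rigidity of triangle groups, arXiv:2004.07137.

\bibitem{BR} M.R. Bridson and A.W. Reid, Nilpotent completions of groups, Grothendieck pairs, and four problems of Baumslag, arXiv:1211.0493.

\bibitem{Bro} K.S. Brown, {\em Cohomology of Groups}, Springer, 1982.

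\bibitem{CG} C. Champetier and V. Guirardel, Limit groups as limits of free groups, {\em Israel J. Math.} 146 (2005), 1--75.

\bibitem{DFPR} J.D. Dixon, E.W. Formanek, J.C. Poland and L. Ribes, Profinite completions and isomorphic finite quotients, {\em J. Pure Appl. Algebra} 23 (1982), 227--231.

\bibitem{EM} B. Eckmann and H. M\"uller, Plane motion groups and virtual Poincar\'e duality of dimension two, {\em Invent. Math.} 69 (1982), 293--310.

\bibitem{EL} A. Eizenbud and A.I. Lichtman, On embedding of group rings of residually torsion free nilpotent groups into skew fields, {\em Trans. Amer. Math. Soc.} 299 (1987), 373--386.

\bibitem{FH} M. Feighn and M. Handel, Mapping tori of free group automorphisms are coherent, {\em Ann. of Math.} 149 (1999), 1061--1077.

\bibitem{Gab} D. Gaboriau, Invariants $\ell^2$ de relations d'\'equivalence et de groupes, {\em Publ. Math. IH\'ES} 95 (2002), 93--150.

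\bibitem{Hall} P. Hall, On the finiteness of certain soluble groups, {\em Proc. London Math. Soc.} 9 (1959), 595--622.

\bibitem{IIKM} V. Ionin, S.O. Ivanov, A. Kuzminskiy and R. Mikhailov, Pronilpotent completions of groups and concordance theory, arXiv:2612.34007.

\bibitem{JZ} A. Jaikin-Zapirain, The finite and soluble genus of finitely generated free and surface groups, preprint.

\bibitem{Ker} S.P. Kerckhoff, The Nielsen realization problem, {\em Ann. of Math.} 117 (1983), 235--265.

\bibitem{KV} O. Kharlampovich and A. Vdovina, Grothendieck pairs, profinite rigidity and splitting epimorphisms, arXiv:2612.37872.

\bibitem{Kie} D. Kielak, Residually finite rationally solvable groups and virtual fibring, {\em J. Amer. Math. Soc.} 33 (2020), 451--486.

\bibitem{Lab} J.P. Labute, On the descending central series of groups with a single defining relation, {\em J. Algebra} 14 (1970), 16--23.

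\bibitem{Lu} W. L\"uck, Approximating $L^2$-invariants by their finite-dimensional analogues, {\em Geom. Funct. Anal.} 4 (1994), 455--481.

\bibitem{LO} W. L\"uck and D. Osin, Approximating the first $L^2$-Betti number of residually finite groups, {\em J. Topol. Anal.} 3 (2011), 153--160.

\bibitem{MR} W.D. Maurer and J.L. Rhodes, A property of finite simple non-abelian groups, {\em Proc. Amer. Math. Soc.} 16 (1965), 552--554.

\bibitem{Mor} I. Morales, On the profinite rigidity of free and surface groups, arXiv:2211.12390.

\bibitem{MS} J.W. Morgan and P.B. Shalen, Valuations, trees, and degenerations of hyperbolic structures, I, {\em Ann. of Math.} 120 (1984), 401--476.

\bibitem{Neu} B.H. Neumann, On ordered division rings, {\em Trans. Amer. Math. Soc.} 66 (1949), 202--252.

\bibitem{RZ} L. Ribes and P. Zalesskii, {\em Profinite Groups}, Springer, 2000.

\bibitem{Se} J.-P. Serre, {\em Galois Cohomology}, Springer, 1997.

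\bibitem{Wil} H. Wilton, On the profinite rigidity of surface groups and surface words, arXiv:2008.12100.

\end{thebibliography}

\end{document}
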